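\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\tom}{\widetilde\omega}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The critical regularity for ergodicity of area-preserving Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical regularity exponent in Anosov's ergodicity theorem on the two-torus. Suppose that the derivative of an area-preserving Anosov diffeomorphism has modulus of continuity $O((\log 1/r)^{-\alpha})$. The classical proof of ergodicity requires the Dini condition $\alpha>1$. We prove that $\alpha>1/2$ suffices, and that the map is then Bernoulli. The exponent is sharp: for every $\alpha<1/2$ there is such a map with a totally disconnected compact invariant set of positive area. The examples come from a realization principle that turns a symbolic measure, controlled only along a compact set, into an area-preserving diffeomorphism.
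\end{abstract}

\tableofcontents

\section{Introduction}

Lowering the regularity of a hyperbolic problem often turns rigidity into flexibility. H\"older potentials on a transitive shift of finite type have analytic pressure functions, whereas Hou, Lin and Tian \cite{HLT} showed that continuous potentials realize every pressure function and entropy spectrum allowed by the general constraints. We locate the corresponding transition for the ergodicity of area.

Anosov \cite{An} proved that volume-preserving $C^2$ Anosov diffeomorphisms are ergodic. His argument rests on bounded distortion, which survives when the derivative is Dini continuous; see \cite{Bk,DGT} for hyperbolic theory in that class. In class $C^1$ there are horseshoes of positive area \cite{Bo}, Anosov foliations that are not absolutely continuous \cite{RY}, nonergodic expanding maps preserving Lebesgue measure \cite{Qu}, and recurrent Anosov diffeomorphisms without an absolutely continuous invariant measure \cite{Ko}. These results leave the following problem open.
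\begin{quote}\itshape
How much regularity of the derivative forces an area-preserving Anosov diffeomorphism to be ergodic?
\end{quote}
We measure regularity on the logarithmic scale.

\begin{definition}
For $\alpha>0$, let $\mathcal A_\alpha$ be the set of $C^1$ Anosov diffeomorphisms $f$ of $\T$ that preserve Lebesgue measure $m$ and satisfy
$$|Df(z)-Df(z')|\le C_f\,\bigl(\log 1/|z-z'|\bigr)^{-\alpha}\qquad\text{for }|z-z'|\le 1/2 .$$
\end{definition}
This modulus is Dini exactly when $\alpha>1$. Our two results show that the critical exponent is $1/2$.

\subsection{Ergodicity beyond the Dini condition}

\begin{theoremalph}\label{A}
If $\alpha>1/2$, then every $f\in\mathcal A_\alpha$ is ergodic, and in fact Bernoulli, with respect to $m$.
\end{theoremalph}

\subsection{Sharpness of the exponent}

Put $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

\begin{theoremalph}\label{B}
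For every $\alpha<1/2$ and $\eps>0$ there is $f\in\mathcal A_\alpha$, $\eps$-close to $A$ in the $C^1$ topology, with a totally disconnected compact invariant set of area greater than $1-\eps$. In particular, $f$ is not ergodic.
\end{theoremalph}

We do not decide the endpoint $\alpha=1/2$, nor whether Theorem~\ref{A} holds in higher dimensions. The closest analogue of our threshold is for $g$-measures. There square-summable variations imply uniqueness \cite{JO}, and a refinement \cite{BHS} of the Bramson--Kalikow example \cite{BK} shows that the exponent $2$ is optimal.

\subsection*{Ideas of the proofs}

Following \cite{HLT}, we work first with invariant measures in proving Theorem~\ref{B}, and the outline resembles the calibration strategy there. One prescribes data on a compact set built from a sequence of finite-type layers, extends the data subject only to an inequality, and represents the result by an object of the required regularity at the very end. Here the layers are Markov measures $\nu_k$, and the extension is an invariant measure $R$ that dominates a multiple of their limit. The selection theorem used in \cite{HLT} gives no modulus of continuity, whereas our explicit construction does. The mass discarded between two layers receives a faint long-range bias, in the spirit of \cite{BK}. The representation step adapts Reifenberg's parametrization \cite{Re} and the multiscale use \cite{RiY} of Moser's method \cite{Mo}.

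For Theorem~\ref{A} we bound the mutual information between the stable and unstable coordinates on \emph{every} small square. It is controlled by a sum of squares of affine approximation errors, to which an estimate of Dorronsoro's type \cite{Do} applies.

\subsection*{Structure of the paper}

Section~\ref{s:pre} collects the tools, and Section~\ref{s:erg} proves Theorem~\ref{A}. Section~\ref{s:real} establishes the realization principle. Section~\ref{s:layers} builds the layers and proves Theorem~\ref{B}. The appendix proves a lemma on Markov measures.

\section{Analytic and symbolic tools}\label{s:pre}

We use the supremum norm in the eigencoordinates of $A$, with the unstable direction horizontal. The ball of radius $r$ about $z$ is $\mathbb B(z,r)$.

\subsection{Analytic tools}

\begin{lemma}[Moser \cite{Mo}]\label{moser}
Let $\rho_0,\rho_1$ be positive continuous densities with $\rho_0-\rho_1=\dv V$. If the field $V/((1-t)\rho_0+t\rho_1)$ is $C^1$, then its time-one map sends $\rho_0m$ to $\rho_1m$.
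\end{lemma}

Let $r_n=\Lambda^{-n}$, where $\Lambda$ is a large constant.

\begin{lemma}\label{LP}
For $1<p<\infty$ and finitely many smooth functions $v_j$ on $\T$,
$$\Bigl\|\sum Dv_j\Bigr\|_p\lesssim_p\Bigl\|\Bigl(\sum\bigl(|v_j|/r_j+r_j|D^2v_j|\bigr)^2\Bigr)^{1/2}\Bigr\|_p .$$
\end{lemma}
\begin{proof}
Apply the $\ell^2$-valued Mikhlin theorem \cite{St} to the multipliers $ir_j\xi/(1+r_j^2|\xi|^2)$ and the functions $(1-r_j^2\Delta)v_j/r_j$.
\end{proof}

Let $\phi_n$ be a fixed smooth radial probability density, rescaled to have support of radius $r_{n+1}$. Let $k_n$ be the radial field supported in the same disc with $\dv k_n=\delta_0-\phi_n$. Then $\|k_n\|_1\lesssim r_n$, and $k_n-k_{n+1}$ is smooth with mean zero.

For nearby maps $u,v$ from a probability space $(\Sigma,R)$ to $\T$, let $S(u,v)$ be the $R$-average of the oriented segments $[u(x),v(x)]$. This is a vector measure with $\dv S(u,v)=u_*R-v_*R$.

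\subsection{Boxes and their charts}

A Markov partition of $A$ into small rectangles gives a mixing shift of finite type $(\Sigma,\sigma)$ and a coding $\pi:\Sigma\to\T$. Area corresponds to a Markov measure, again denoted by $m$. The right continuations of a word, of a given length, are linearly ordered by horizontal position. Its left continuations are ordered by vertical position.

A \emph{box} consists of the sequences that show a given word around the origin and whose left and right continuations lie in given order intervals. Its \emph{window} is the longest interval around the origin on which all its points agree.

A nondecreasing function $q(\cdot)$ will be fixed in Section~\ref{s:layers}. If the window has length $\ell$, specifying $q(\ell)$ further letters on each side gives the \emph{cells} of the box, arranged in rows and columns. We only use boxes that are unions of their cells. A subbox made of cells of $B$ has this property.

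Let $R$ be a fully supported invariant probability on $\Sigma$. The \emph{chart} $Q_B:B\to[-1,1]^2$ has first coordinate
$$2R(\text{columns of $B$ to the left of }x)/R(B)-1 ,$$
and its second coordinate is defined likewise with rows. The \emph{defect} of $B$ is
$$\kappa(B)=\sup\Bigl|\frac1{R(B)}\int_B(\psi1_E)\circ Q_B\,dR-\frac14\int_E\psi\Bigr| ,$$
where $E\subset[-1,1]^2$ is a rectangle and $|\psi|,\operatorname{Lip}\psi\le1$. Rows and columns have relative mass $O(\kappa(B))$. Hence, if $B'\subset B$ is a box and $Q_B(B')$ spans a rectangle with sides at least $s$, then
\begin{equation}\label{sub}
Q_{B'}=T\circ Q_B+O_s(\kappa(B)),\qquad \kappa(B')=O_s(\kappa(B)),
\end{equation}
where $T$ is the diagonal affine map from that rectangle onto $[-1,1]^2$. Invariance of $R$ gives $Q_{\sigma B}\circ\sigma=Q_B$.

\section{Ergodicity above the critical exponent}\label{s:erg}

Fix $f\in\mathcal A_\alpha$ with $\alpha>1/2$. In this section a rectangle is bounded by two stable and two unstable arcs of $f$. It is an \emph{$r$-square} if $r$ is small and its sides are comparable to $r$. Since $E^s$ and $E^u$ are continuous, an $r$-square is within $o(r)$ of a parallelogram.

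\subsection{Deviation of the foliations from parallel lines}

With $P$ ranging over affine maps and $C_0$ large, put
$$\beta(z,s)=2^s\inf_P\sup_{\mathbb B(z,2^{-s})}|f-P|,\qquad
b(z,s)=s^{-2}+\sum_{|k|,\,|s'-s|\le C_0\log s}\beta(f^kz,s').$$
Note that $\beta(z,s)\lesssim s^{-\alpha}$.

\begin{lemma}\label{carl}
If $\mathbb B$ has radius $2^{-n}$, then $\sum_{s\ge n}\int_{\mathbb B}b(z,s)^2dz\lesssim n^{-2\alpha}(\log n)^6m(\mathbb B)$.
\end{lemma}
\begin{proof}
Near a ball of radius $2^{-S}$, write $f$ as an affine map plus a function $v$ on $\mathbb R^2$, where $|Dv|\lesssim S^{-\alpha}$ and the support of $v$ has diameter $O(2^{-S})$. Let $v_j$ be its Littlewood--Paley pieces. Taylor's formula for $j\le s$, together with the local Bernstein inequality, gives
$$\int\beta_{v_j}(z,s)^2dz\lesssim\min(1,4^{j-s})\|Dv_j\|_2^2 .$$
For $j>s$ this is the estimate $\int\sup_{\mathbb B(z,2^{-s})}|v_j|^2dz\lesssim4^{j-s}\|v_j\|_2^2$. The pieces with $j>s+\log_2S$ together contribute $O(S^{-1-\alpha})$ to $\beta$. By Cauchy--Schwarz and Plancherel, the mean of $\sum_{s=S}^{4S}\beta(\cdot,s)^2$ on the ball is $O(S^{-2\alpha}\log^2S)$.

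Now let $S=2^in$ and $|k|\le C_0\log 2S$. Cover $f^k\mathbb B$ by balls of radius $2^{-S}S^{-C}$ and total area $O(m(\mathbb B))$. Apply the last estimate to these balls, and use the pointwise bound on the $O(\log S)$ coarser scales. This bounds the terms $S\le s<2S$ by $CS^{-2\alpha}(\log S)^6m(\mathbb B)$. Sum over $i$.
\end{proof}

\begin{lemma}\label{cross}
Let $Q\ni z$ be a $2^{-s}$-square. Let $E$ be the part of $Q$ on one side of an unstable arc, and $E'$ the part on one side of a stable arc. Then
$$|m(E\cap E'\mid Q)-m(E\mid Q)\,m(E'\mid Q)|\lesssim b(z,s).$$
\end{lemma}
\begin{proof}
Put $r=2^{-s}$, $z_k=f^{-k}z$ and $J_k=\|Df^{-k}|E^s(z)\|$. Choose $K=O(\log s)$ with $J_K\ge s^2$. Distortion is bounded for $K$ steps, so $f^{-k}Q\subset\mathbb B(z_k,CrJ_k)$ for $k\le K$. Let $P_k$ be the linear part of a best affine approximation of $f$ on this ball, and let $\beta_krJ_k$ be the error. Then $P_k=Df(z_k)+O(s^{-\alpha})$.

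Take a covector $\xi_K$ annihilating $E^u(z_K)$, put $\xi_{k-1}=\xi_kP_k^{-1}$, and normalize $|\xi_0|=1$. By cone contraction, $\ker\xi_k$ is $O(s^{-\alpha})$-close to $E^u(z_k)$. Hence $|\xi_k|\asymp1/J_k$.

For $y,y'$ on one unstable arc of $Q$, the vectors $v_k=f^{-k}y'-f^{-k}y$ satisfy $v_{k-1}=P_kv_k+O(\beta_krJ_k)$ and $|v_K|\lesssim r$. Therefore
$$|\xi_0(v_0)|\lesssim r\Bigl(s^{-2}+\sum\beta_k\Bigr)\lesssim r\,b(z,s).$$
So the unstable arcs of $Q$ lie within $O(rb)$ of parallel lines. The same argument, with the inverses of the affine approximations along the forward orbit, applies to the stable arcs. For exactly parallel lines, $E$ and $E'$ are independent.
\end{proof}

\subsection{Mutual information on small squares}

For a random point of a square $Q$, let $I(Q)$ be the mutual information between its stable arc and its unstable arc in $Q$.

\begin{proposition}\label{info}
$I(Q)\to0$ uniformly over $2^{-n}$-squares as $n\to\infty$.
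\end{proposition}
\begin{proof}
Bisect $Q$ repeatedly by unstable arcs into strips of equal area. Let $J_j(z)$ be the strip of generation $j$ containing $z$, and let $\epsilon_j=\pm1$ record which half of it is $J_{j+1}(z)$. Bisect each strip repeatedly by stable arcs into pieces of equal area. This gives rectangles $Q_{ij}(z)\subset J_j(z)$ of area $2^{-i-j}m(Q)$.

Put $Z_{ij}=\mathbb E[\epsilon_j\mid Q_{ij}]$. This is a martingale in $i$ with $Z_{0j}=0$. The chain rule for information gives $I(Q)\le\sum_j\mathbb EZ_{\infty j}^2$. Stopping when $|Z_{ij}|$ first exceeds $1/2$, we obtain
\begin{equation}\label{Isum}
I(Q)\le4\sum_{i,j}\mathbb E\bigl[(Z_{i+1,j}-Z_{ij})^2\,;\ |Z_{ij}|\le1/2\bigr].
\end{equation}

For each rectangle $Q_{ij}$ choose integers $t,s$ such that $f^tQ_{ij}$ is a $2^{-s}$-square. Since $f$ preserves area, Lemma~\ref{cross} gives $|Z_{i+1,j}-Z_{ij}|\lesssim b(f^tz,s)$.

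For fixed $z$, each pair $(t,s)$ occurs only boundedly often in \eqref{Isum}. Indeed, $s$ determines $i+j$ up to $O(1)$. Moreover, if $|Z_{ij}|\le1/2$, then the stable arc of $f^tJ_{j+1}$ through $f^tz$ is at most $0.8$ times as long as that of $f^tJ_j$. So only $O(1)$ values of $j$ occur.

Let $\tau_t(y)$ be the length of the shorter of the two arcs of $f^tQ$ through $y$. Then $\tau_t\lesssim2^{-n-c|t|}$, and only scales $2^{-s}\lesssim\tau_t(f^tz)$ occur. The set $f^tQ$ fills a definite proportion of each ball $\mathbb B(y,\tau_t(y))$. Apply Vitali's covering lemma to these balls, and Lemma~\ref{carl} to fixed dilates of the selected ones. The result is
$$I(Q)\lesssim\sum_{t\in\mathbb Z}(n+|t|)^{-2\alpha}\log^6(n+|t|),$$
which tends to zero because $\alpha>1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

Suppose that $E$ agrees mod $0$ with a union of stable leaves and also with a union of unstable leaves. On a square $Q$, the indicator of $E$ is a function of either arc, so its entropy is at most $I(Q)$.

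Let $Q_n(z)$ be the square spanned by the arcs of length $2^{-n}$ centred at $z$. For large $n$, Proposition~\ref{info} shows that the continuous function $z\mapsto m(E\mid Q_n(z))$ omits the value $1/2$. Since $\T$ is connected, $E$ and its complement cannot both have density points. Thus $E$ is trivial. By Hopf's argument every invariant set is of this kind, so $f$ is ergodic.

As $f$ is conjugate to a linear map \cite{Fr}, it has a generating Markov partition bounded by stable and unstable arcs of finitely many periodic points. Its two tail algebras coincide mod $0$, by the Rokhlin--Sinai theorem. Outside the leaves of those periodic points, forward tail sets are unions of stable leaves and backward tail sets are unions of unstable leaves. Hence both tails are trivial.

Since $I(Q)<\infty$ for small squares, the joint law of past and future has a density with respect to the product of their laws. The conditional expectations of this density on the remote past and remote future converge to $1$ in $L^1$. So the partition is weak Bernoulli, and $f$ is Bernoulli \cite{FO}. \qed

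\section{Realization from calibrated measures}\label{s:real}

From now on $0<\gamma<1/10$, $\alpha=1/2-2\gamma$ and $\bar a_n=n^{-1/2+3\gamma/2}$. Levels are indexed by $n\ge n_0$, and $o(1)$ refers to $n_0\to\infty$.

\subsection{Calibrated measures and the realization principle}

Let $R$ be a fully supported invariant probability on $\Sigma$. Let $\G_n\subset\Sigma$ be decreasing sets, with $\G_n$ depending on the coordinates in $[-n^2/2,n^2/2]$. The first hypothesis says that $R$ looks like area at the initial scale.
\begin{enumerate}[label=(R\arabic*)]
\item There are a map $h_{n_0}=\pi+O(r_{n_0}/n_0)$ and boxes $B_{n_0}(x)$ for $x\in\G_{n_0}$. They depend only on a subinterval of $[-n_0^2/2,n_0^2/2]$ on which $R$ and $m$ have the same marginal. Each $B=B_{n_0}(x)$ contains $\pi^{-1}\mathbb B(\pi x,\frac34r_{n_0})$ and has $\kappa(B)\le1/n_0$. On it, $\pi=\pi x+r_{n_0}Q_B+O(r_{n_0}/n_0)$.
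\end{enumerate}
A \emph{chain} at $x$ is a sequence of boxes $B_{n_0}(x)=B_{n_0}\supset\dots\supset B_n\ni x$ with three properties. Each $B_{j+1}$ is made of cells of $B_j$. The columns of $B_j$ that it meets carry at most half of $R(B_j)$, and so do the rows. Finally, $R(B_{j+1})\ge\Lambda^{-3}R(B_j)$.
\begin{enumerate}[label=(R\arabic*),resume]
\item For every chain up to level $n$ at a point of $\G_n$, the cells of $B_n$ depend on $[-n^2/2,n^2/2]$, and
$$\sum_{j=n'}^n\kappa(B_j)^2\le\bar a_{n'}^2\qquad(n_0\le n'\le n).$$
Every infinite chain at $x\in\bigcap\G_n$ shrinks to $\{x\}$.
\end{enumerate}

\begin{proposition}\label{real}
Let $\Lambda$ and then $n_0$ be large, and assume {\rm(R1)} and {\rm(R2)}. There are sets $X_n$ with $R(X_n)\le n^{-500}$ and the following properties.
\begin{enumerate}[label=(\alph*)]
\item $X_n$ depends on the coordinates in $[-n^2,n^2]$. Its construction uses only the marginal of $R$ there and the sets $\G_j$, $j\le n$.
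\item Let $K$ be the set of points whose orbits stay in every $\G_n\setminus X_n$. There is $f\in\mathcal A_\alpha$, at $C^1$ distance $o(1)$ from $A$, with an invariant set homeomorphic to $K$ of area at least $(1-o(1))R(K)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{real}}

We construct inductively sets $G_n$, chains $B_n(x)$ for $x\in G_n$, maps $h_n:\Sigma\to\T$, and pairs $u_n=(F_n,g_n)$ of smooth maps with $Du_n=(A,\mathrm{Id})+o(1)$. Start with $G_{n_0}=\G_{n_0}$, and put
\begin{align*}
X_n&=\{x\in G_n:\ |Du_n-Du_j|(h_nx)>n^{-\alpha}\text{ for some }j\in[\max(n_0,n/2),n]\},\\
G_{n+1}&=\G_{n+1}\cap\textstyle\bigcap_{|i|\le1}\sigma^i(G_n\setminus X_n).
\end{align*}
Then $K=\bigcap G_n$. All choices at level $n$ involve only the cells of boxes in chains up to that level, which gives (a). Put
$$\eps_n(x)=2^{n_0-n}/n_0+\sum_{j=n_0}^n2^{j-n}\kappa(B_j(x)).$$
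By (R2), $\sum_{j=n'}^n\eps_j(x)^2\lesssim\bar a_{n'}^2$.

\medskip\noindent\emph{Step 1: coordinates.}
For $x\in G_n$ write $Q=Q_{B_n(x)}$ and $e=C_1\eps_n(x)$, where $C_1$ is large in terms of $\Lambda$. We maintain the following properties, which hold at level $n_0$ by (R1).
\begin{enumerate}[label=(\roman*)]
\item On $B_n(x)$ we have $|h_n-\Phi\circ Q|\le\Lambda^{-2}er_n$, for a map $\Phi$ with $|D^2\Phi|\le er_n$. The matrix $D\Phi/r_n$ has diagonal entries $1+o(1)$ and off-diagonal entries of size at most $1/100$.
\item $Q(x)=o(1)$ and $h_n^{-1}\mathbb B(h_nx,r_n/2)\subset B_n(x)$.
\end{enumerate}
Let $\ell=\ell_n^x$ be the affine Taylor approximation of $\Phi$ at $Q(x)$. Write its linear part as $r_n(d_{ij})$, and put $r'=r_{n+1}$.

For $x\in G_{n+1}$, let $B_{n+1}(x)$ be the $Q$-preimage of the rectangle centred at $Q(x)$ with half-sides $1/(\Lambda d_{11})$ and $1/(\Lambda d_{22})$. Define $B^+(x)$ likewise with half-sides $10/\Lambda$.

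Choose $x_i\in G_{n+1}$ so that the points $h_nx_i$ form a maximal $r'$-separated subset of $h_nG_{n+1}$. Choose standard bumps $\zeta_i$ supported in $\mathbb B(h_nx_i,5r')$, whose sum is at most $1$ and equals $1$ within $3r'$ of $h_nG_{n+1}$. Let $h^{(i)}$ be a best uniform approximation of $h_n$ on $B^+(x_i)$ by an affine function of $Q_{B^+(x_i)}$. By (i) and (ii), $\zeta_i\circ h_n$ vanishes outside $B^+(x_i)$. Set
$$h_{n+1}=h_n+\sum_i(\zeta_i\circ h_n)\,(h^{(i)}-h_n).$$

Fix $x\in G_{n+1}$, and consider the indices $i$ that contribute on $B_{n+1}(x)$. By (i) and (ii), $B^+(x_i)\subset B_n(x)$. Its $Q$-image has sides at least $1/\Lambda$ and lies within $20/\Lambda$ of $Q(x)$. In that region $|h_n-\ell Q|\le Cer'/\Lambda$, with $C$ independent of $\Lambda$.

Put $\kappa=\kappa(B_n(x))$ and $t=Ce/\Lambda+C_\Lambda\kappa$. By optimality and \eqref{sub}, there are affine maps $\ell_i$ with
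$$|h^{(i)}-\ell_iQ|\le C_\Lambda\kappa r'\ \text{ on }B^+(x_i),\qquad|\ell_i-\ell|\le Ctr'\ \text{ in that region}.$$
Hence on $B_{n+1}(x)$,
$$|h_{n+1}-\Psi\circ Q|\le(Ct^2+C_\Lambda\kappa)r',\qquad\text{where }\Psi=\ell+\sum(\zeta_i\circ\ell)(\ell_i-\ell).$$
In the chart of $B_{n+1}(x)$, the map $\Psi-\ell$ has $C^2$ norm at most $Ctr'$. Since $\eps_{n+1}\ge\eps_n/2$ and $\kappa\le e/C_1$, the two inequalities in (i) follow at level $n+1$ once $\Lambda$, $C_1$ and $n_0$ are large.

The diagonal entries are $1+o(1)$ by the choice of half-sides. The slopes of the images of the two axes change by $o(1)$, and Step 2 bounds them. Property (ii) follows from (i), since $h_{n+1}-h_n=o(r')$.

From now on constants may depend on $\Lambda$. If $x'\in G_n\cap B_n(x)$, then $B_j(x')\subset B_{j-1}(x)$ for $n_0<j\le n$. So \eqref{sub} gives $\eps_n(x')\lesssim\eps_n(x)$. Consequently
\begin{equation}\label{move}
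|h_{n+1}-h_n|\lesssim\eps_n(x)r_n\quad\text{on }h_n^{-1}\mathbb B(h_nx,r_n/4),
\end{equation}
and $|h_{n+1}-h_n|\lesssim\bar a_nr_n$ everywhere.

For $n>n_0$, let $U_n$ be the closed $r_n/8$-neighbourhood of $h_nG_n$. Let $\chi_n$ be a standard cutoff supported in $U_n$ and equal to $1$ within $r_n/16$ of $h_nG_n$. Put $U_{n_0}=\T$ and $\chi_{n_0}=1$. Then $\chi_n=1$ near $U_{n+1}$.

\medskip\noindent\emph{Step 2: dynamics.}
For $x\in G_{n+1}$ put $a_n(x)=\eps_n(x)+\eps_n(\sigma x)$. We claim that there is an affine map $P_n^x=\ell_n^{\sigma x}T(\ell_n^x)^{-1}$, with $T$ diagonal, such that
\begin{equation}\label{dyn}
|h_n\circ\sigma-P_n^x\circ h_n|\lesssim a_n(x)r_n\quad\text{on }B_{n+1}(x).
\end{equation}
At the previous level the corresponding map has linear part $DF_n(h_nx)+o(1)=A+o(1)$; initially we use $A$ itself. By (ii), $\sigma B_{n+1}(x)$ is therefore a subbox of $B_n(\sigma x)$ with sides comparable to $1/\Lambda$. Now \eqref{dyn} follows from \eqref{sub} and $Q_{\sigma B}\circ\sigma=Q_B$.

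This also controls the slopes. If $x\in G_{n+1}$ and $n>n_0$, then $y=\sigma^{-1}x\in G_n$. The map $P_{n-1}^y$ sends the image of the horizontal axis under $\ell_{n-1}^y$ to its image under $\ell_{n-1}^x$, up to translation. It contracts slopes of size at most $1/99$ to slopes of size at most $1/200$. The vertical axis is treated with $(P_{n-1}^x)^{-1}$. This completes (i).

Put $F_{n_0}=A$. Write $\chi_{n+1}=\sum\vartheta_i$, with standard bumps $\vartheta_i$ supported in $\mathbb B(h_{n+1}y_i,r_{n+1}/4)$, $y_i\in G_{n+1}$. Set
$$F_{n+1}=F_n+\sum\vartheta_i\,(P_n^{y_i}-F_n).$$
Near $h_nx$, all affine maps entering $F_n$ and $F_{n+1}$ differ from $P_{n-1}^x$ by $O(a_n(x)r_n)$, since they satisfy \eqref{dyn} on common subboxes of definite size. Thus $|D^j(F_{n+1}-F_n)|\lesssim_j a_n(x)r_n^{1-j}$ there.

\medskip\noindent\emph{Step 3: area.}
Put $\mu_n=(h_n)_*R$ and $\rho_n=\mu_n*\phi_n$. Then $\rho_{n+1}-\rho_n=\dv V_n$, where
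$$V_n=\mu_n*(k_n-k_{n+1})+S(h_{n+1},h_n)*\phi_{n+1}.$$
By (i), (ii) and the definition of $\kappa$, for each $x\in G_n$ there is $c>0$ such that
\begin{equation}\label{flat}
\Bigl|\int\psi\,d\mu_n-c\int\psi\,dm\Bigr|\lesssim c\,\eps_n(x)\,r_n^3\operatorname{Lip}\psi
\end{equation}
for $\psi$ supported in $\mathbb B(h_nx,r_n/2)$.

Define $\tilde\rho_{n_0}=\rho_{n_0}$ and $\tilde\rho_{n+1}=\tilde\rho_n+\dv(\chi_{n+1}V_n)$, so that $\tilde\rho_n=\rho_n$ where $\chi_n=1$. We construct $g_n$ sending $\tilde\rho_nm$ to $m$. By (R1), $\rho_{n_0}-1$ is the divergence of a field whose $j$th derivatives are $O(r_{n_0}^{1-j}/n_0)$. Lemma~\ref{moser} gives $g_{n_0}$.

Given $g_n$, the identity $\tilde\rho_n=\det Dg_n$ shows that $c=1+o(1)$. Then \eqref{move} and \eqref{flat} give $|D^jV_n|\lesssim_j\eps_n(x)r_n^{1-j}$ near $h_nx$. Let $g_{n+1}$ be the map of Lemma~\ref{moser} for the field $\chi_{n+1}V_n$, followed by $g_n$. By the chain rule and induction, $|D^2g_{n+1}|\lesssim\eps_n(x)/r_n$ near $h_nx$.

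\medskip\noindent\emph{Step 4: cancellation.}
The increment $v_j=u_{j+1}-u_j$ is supported in $U_{j+1}$. For $x\in G_{j+1}$, Steps 2 and 3 give
$$|v_j|/r_j+|Dv_j|+r_j|D^2v_j|\lesssim a_j(x)\quad\text{on }\mathbb B(h_jx,r_j/5).$$
For a given $z$, consider the last $j<n$ with $z\in U_{j+1}$. One point $x\in G_{j+1}$ serves in this estimate for that index and all earlier ones. Lemma~\ref{LP} therefore gives
$$\|Du_n-Du_{n'}\|_p\lesssim_p\bar a_n\qquad(n/2\le n'\le n).$$

If $x\in X_n$, one of these differences exceeds $n^{-\alpha}/2$ throughout $\mathbb B(h_nx,r_n/10)$, because $|D^2u_j|\lesssim\bar a_j/r_j$. A covering argument with \eqref{flat}, followed by Chebyshev's inequality, gives $R(X_n)\lesssim_p n^{1-p\gamma/2}$. We take $p$ large.

Points of $G_n$ lie in no $X_j$ with $j<n$. Summing over dyadic ranges, up to the last level at which a point lies in $U_j$, we get
$$\|Du_n-Du_{n'}\|_\infty\lesssim(n')^{-\alpha}\qquad(n\ge n').$$
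This closes the induction. It also shows that $u_n$ converges in $C^1$ to a pair of diffeomorphisms $(F,g)$. Together with $|D^2u_n|\lesssim\bar a_n/r_n$, it shows that $DF$ and $Dg$ have modulus $O((\log1/r)^{-\alpha})$.

\medskip\noindent\emph{Step 5: correction off the invariant set.}
Put $h=\lim h_n$, $\mu=h_*R$, $\rho=\det Dg$ and $K'=h(K)=\bigcap U_n$. By (ii) and (R2), $h$ is injective on $K$. So $K'$ is totally disconnected. By \eqref{dyn},
\begin{equation}\label{conj}
|F\circ h-h\circ\sigma|\lesssim\bar a_nr_n\quad\text{on }h^{-1}U_n .
\end{equation}
In particular, $FK'=K'$ and $F^{\pm1}U_{n+1}\subset U_n$.

Let $s$ be the density of $F_*(\rho m)-\rho m$. Since $R$ is invariant,
$$s=\dv W,\qquad W=S(F\circ h,h\circ\sigma)+W_1-F_*W_1,\qquad W_1=\sum_j(1-\chi_{j+1})V_j .$$
We claim that $|W|(\mathbb B(z,r_n))\lesssim n^{-\alpha}r_n^3$ for $z\in U_n\setminus U_{n+1}$.

For the first term this follows from \eqref{conj}. In $W_1$, only indices $j\ge n-2$ contribute near $z$. For these, \eqref{move} and \eqref{flat} show that near $z$ the measure $\mu_j$ is within $O(\bar a_nr_n^3)$ of a multiple of $m$, when tested against $1$-Lipschitz functions. At the first levels we use (R1) instead of \eqref{flat}. Hence
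$$\int_{\mathbb B(z,r_n)}|V_j|\lesssim\min(\bar a_nr_n^3,\ r_jr_n^2).$$
The sum over $j$ is $O(\bar a_nr_n^3\log n)$, which proves the claim.

On $U_n\setminus U_{n+1}$ we have $|D^js|\lesssim n^{-\alpha}r_n^{-j}$ for $j=1,2$. The claim then gives the same bound for $j=0$. With $\psi_n=\chi_n-\chi_{n+1}$, put
$$V=\sum_n\Bigl[(\psi_nW)*\phi_{n+1}+(\psi_ns)*k_{n+1}+(\nabla\chi_n\cdot W)*(k_{n+1}-k_n)\Bigr].$$
Summation by parts gives $\dv V=s$ off $K'$. Moreover $|D^jV|\lesssim n^{-\alpha}r_n^{1-j}$ on $U_n\setminus U_{n+1}$ for $j\le2$, and the fields $V/(\rho+ts)$, $0\le t\le1$, obey the same bounds. So these fields extend by zero to $K'$ as $C^1$ fields whose derivatives have modulus $O((\log1/r)^{-\alpha})$. As $K'$ is nowhere dense, $\dv V=s$ everywhere.

Lemma~\ref{moser} gives a diffeomorphism $\Gamma$ of the same regularity that fixes $K'$ and sends $F_*(\rho m)$ to $\rho m$. The map $f=g\Gamma Fg^{-1}$ preserves $m$ and $gK'$. It is $C^1$ close to $A$, hence Anosov. Finally, $\rho_n=1+o(1)$ within $r_n/16$ of $h_nG_n$. Thus $R(K)\le(1+o(1))m(U_n)$ for all $n$, and $m(gK')\ge(1-o(1))R(K)$. \qed

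\section{Nonergodicity below the critical exponent}\label{s:layers}

We first build the layers and the measure $R$. We then isolate the words along which $R$ is nearly a product, verify (R1) and (R2), and apply Proposition~\ref{real}.

\subsection{Nested Markov layers}

For a stationary measure $\nu$, let $\beta_\nu(s)$ be the total variation distance between the joint law of past and future, separated by $s$ letters, and the product of their laws. The next lemma is proved in the appendix.

\begin{lemma}\label{trim}
Let $\nu$ be a stationary Markov probability of order $M$ with $\beta_\nu(M)\le\delta^2$. Let $H$ be a set of words of length $M$ with $\nu(H)\le\delta$. If $\delta M$ is small enough, there is a stationary Markov probability $\nu'$ of order $M$ with
$$\nu'(H)=0,\qquad\nu'(w)\le e^{C\delta(M+|w|)}\nu(w),\qquad\beta_{\nu'}(s)\le C2^{-s/(4M)} .$$
\end{lemma}

Put $L_0=1$, take $L_1$ large, and let $L_{k+1}=\lfloor L_k^{1+\gamma}\rfloor$. At stage $k$ we write
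$$L=L_k,\quad N=L_{k+1},\quad M=2L_{k-1},\quad q=\lceil\log^2L\rceil,$$
$$\delta=L^{-100},\quad\theta=1/\log L,\quad d=L^{-1/2}.$$
A box belongs to stage $k$ if its window has length in $[L,N)$, and its cells are then defined with this $q$. Put $c_0=1$ and $c_k=c_{k-1}-\theta$. The limit $c_\infty$ is close to $1$.

Stage $k$ produces a Markov probability $\nu_k$, an invariant measure $\omega_k$ of mass $\theta$, and sets $H_k\subset H_k^+$ of words of length $2N$ with $\nu_k(H_k^+)\le2\delta^2N^{10}$. We put
$$R_k=c_k\nu_k+\omega_1+\dots+\omega_k .$$

Let $\nu_0=\nu_1=\nu_2=m$. For $k\ge3$, obtain $\nu_k$ by applying Lemma~\ref{trim} to $\nu_{k-1}$ and $H_{k-2}^+$. The mixing hypothesis comes from the previous stage, and $\nu_{k-1}(H^+_{k-2})\le4L_{k-2}^{-189}\le\delta$.

Write $\nu=\nu_{k-1}$, $\nu'=\nu_k$ and $\tom=c_{k-1}\nu-c_k\nu'$. On words of length at most $2N$,
\begin{equation}\label{dom}
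\nu'\le2\nu,\qquad\theta\nu/2\le\tom\le\nu .
\end{equation}
With constants independent of $k$, we also have
\begin{equation}\label{guess}
\sum_{|w|=n}\max_{|b|=s}\nu_k(wb)\le Ce^{-cs}\qquad(n\ge M),
\end{equation}
and likewise on the left. Indeed, this holds for $m$. The sum is independent of $n\ge M$, and each stage multiplies it by at most $e^{C\delta(M+s)}$.

We use the following identity twice. If $\mu_i=\mu_i^-\otimes\mu_i^+$ are probabilities and $t\in\mathbb R$, then $t\mu_1+(1-t)\mu_2$ differs from the product of its marginals by
\begin{equation}\label{mix}
t(1-t)\,(\mu_1^--\mu_2^-)\otimes(\mu_1^+-\mu_2^+).
\end{equation}

\subsection{Marking the discarded mass}

Let $\omega^0$ be the Markov extension of the marginal of $\tom$ on words of length $2L$. We claim that
\begin{equation}\label{tv}
\sum_{|v|=2N}|\omega^0(v)-\tom(v)|\le\delta^2N^5 .
\end{equation}
For $L\le|w|\le 2N-2$, let $\Delta^\pm(w)$ be the $\ell^1$ distance between the laws under $\nu$ and $\nu'$ of the letter following, or preceding, $w$. Each has $\nu'$-mean $O(\delta M)$, and they depend on opposite ends of $w$. By \eqref{mix} and the mixing of $\nu'$, summing over letters $a,b$ and words $w$ of one length gives
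$$\sum\Bigl|\tom(awb)-\frac{\tom(aw)\tom(wb)}{\tom(w)}\Bigr|\le\frac2\theta\,\mathbb E_{\nu'}[\Delta^-\Delta^+]\lesssim\frac{(\delta M)^2}\theta .$$
Replace the conditional probabilities of $\tom$ by those of $\omega^0$, dropping one conditioning letter at a time. This costs at most $4N^2$ such terms, and \eqref{tv} follows.

Next choose signs $\varsigma(w,a,b)=\pm1$. Let $\omega_k=\omega^0$ on words of length at most $4L$. Define it on longer words by
$$\omega_k(awb)=\frac{\omega_k(aw)\,\omega_k(wb)}{\omega_k(w)}\,\bigl(1+y(awb)\bigr).$$
Here $y=0$ unless $4L<|awb|\le4L+q$, in which case
$$y(awb)=d\sum_{a',b'}\varsigma(w,a',b')\bigl(1_{a=a'}-p^-(a')\bigr)\bigl(1_{b=b'}-p^+(b')\bigr),$$
where $p^\pm$ are the laws, already defined, of the letters adjacent to $w$.

Since $y$ is centred in each letter and $|y|\le4d$, this defines an invariant measure. By induction $\omega_k=Z_k\omega^0$, where $Z_k(v)$ is the product of $1+y$ over the subwords of $v$.

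The measures $R_k$ and $R_{k-1}$ agree on words of length $2L_k$. So they converge to an invariant probability $R$. It has full support because $\omega_1$ does.

\subsection{Good words}

Let $x$ be a word of length $2N$. Let $w$ be a subword of length at least $L$, preceded and followed in $x$ by blocks $a,b$ of length $q$. Define
$$\eta^+=\min\Bigl\{1,\ \max_{I\ni b}\frac{\sum_{b'\in I}|\nu(b'\mid w)-\nu'(b'\mid w)|}{\nu'(I\mid w)}\Bigr\},$$
where $I$ is an order interval of continuations. For fixed $x$, this depends only on the right end of $w$. Define $\eta^-$ symmetrically. Put
$$\omega^{\rm old}(v)=\sum_{j<k}\omega_j(v)\,1\{Z_j(v)\le e^{-q^2}\}.$$
Its total mass on words of any one length is at most $e^{-q^2}$.

Call $x$ \emph{good} if $\nu'(x)>0$ and the following hold for all such $w$.
\begin{enumerate}[label=(G\arabic*)]
\item Every subword $v$ of length at least $L$ satisfies $\nu(v)+R_k(v)\le\delta^{-2}\nu'(v)$, $\omega^{\rm old}(v)\le\delta^{20}\nu'(v)$ and $|\omega^0(v)-\tom(v)|\le\nu'(v)/L$.
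\item Every left or right continuation of $w$ of length $q$ has conditional probability at most $\delta^{20}$, under both $\nu$ and $\nu'$.
\item Among the continuations with the same first letter as $b$, those on each side of $b$ have $\nu'(\cdot\mid w)$-mass at least $\delta^2$. The symmetric statement holds for $a$.
\item If $J\ni a$ and $I\ni b$ are order intervals of $\nu'(\cdot\mid w)$-mass at least $\delta^2$, then $\sum_{a'\in J,\,b'\in I}|(\omega^0-\tom)(a'wb')|\le\nu'(JwI)/L$.
\item $\min(\eta^-,\eta^+)\le1/L$. The sums of $(\eta^+)^2$ over right ends and of $(\eta^-)^2$ over left ends are at most $q^2$.
\item If $vv'$ is a subword and $|v'|\ge N/4$, then $Z_k(vv')\le\exp(-L^{\gamma/2})Z_k(v)$. Here $v$ may be empty.
\end{enumerate}
Let $H_k$ be the set of words that are not good.

\begin{lemma}\label{good}
The signs can be chosen so that $\nu'(H_k)\le\delta^2N^{10}$.
\end{lemma}
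\begin{proof}
There are $O(N^2)$ subwords, and we treat each separately. Markov's inequality, with \eqref{dom}, \eqref{guess} and \eqref{tv}, handles (G1) and (G2) for every choice of signs. Given (G2), condition (G3) fails with probability $O(\delta^2)$.

For (G4), pass to the quantile coordinates of the product measure $\nu'(\cdot\mid w)$. An offending rectangle lies in a rectangle of comparable area, centred at our point, having one of $O(q)$ dyadic shapes. Fubini's theorem, Markov's inequality and \eqref{tv} bound the probability by $CqL\delta^2N^5$.

For (G5), the one-dimensional weak maximal inequality gives $\nu'(\eta^\pm>1/L)\lesssim\delta ML$. By mixing, both events occur with probability $O((\delta ML)^2)$.

Now apply the same inequality at level $t\in(0,1)$ to the part of $|\nu(\cdot\mid w)-\nu'(\cdot\mid w)|$ where its density exceeds $t/2$. Integrating in $t$ gives
$$\mathbb E_{\nu'}[(\eta^+)^2\mid w]\lesssim\mathsf h(w):=\sum_{b'}\bigl(\sqrt{\nu(b'\mid w)}-\sqrt{\nu'(b'\mid w)}\bigr)^2 .$$
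Let the right end run through one residue class modulo $q$. Both
$$\prod e^{\mathsf h/2}\sqrt{\nu(b\mid w)/\nu'(b\mid w)}\qquad\text{and}\qquad\prod\exp\bigl((\eta^+)^2-C\mathsf h\bigr)$$
are $\nu'$-supermartingales. Outside probability $2\delta^2$, they are at most $\delta^{-2}$. The likelihood ratios telescope, and their product is at least $\delta^2/2$ by \eqref{dom} and (G1). Hence $\sum\mathsf h$ and $\sum(\eta^+)^2$ are $O(\log L)$. Sum over the residue classes, and argue symmetrically on the left.

It remains to treat (G6). By \eqref{guess}, we may discard the words in which two different positions carry the same subword of length $L$. Fix one of the remaining words satisfying (G1) and (G2). For it $\omega^0(b\mid w)\le1/2$. So among any $q$ consecutive positions with at least $2L$ predecessors, one has forward conditional probability at most $1-1/(2q)$. The same holds backwards. The laws $p^\pm$ differ from those of $\omega^0$ by factors $1+O(qd)$.

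Consequently at least $N/(5q)$ of the factors of $Z_k(vv')/Z_k(v)$ belong to subwords of length in $(4L,4L+q]$ both of whose end letters have $p^\pm\le1-1/(4q)$. Choose the signs independently and fairly, and reveal them in order of word length. The subwords concerned have distinct interiors, so each $y$ has conditional mean zero. For the factors just described, its conditional variance is at least $d^2(4q)^{-4}$.

Since $\mathbb E\sqrt{1+y}\le\exp(-\mathbb Ey^2/10)$, the ratio in (G6) has square root of mean at most $\exp(-cL^\gamma q^{-5})$. So (G6) fails with superpolynomially small probability. Fubini's theorem provides the signs.
\end{proof}

\subsection{Verification of the calibration conditions}

Let $\lambda>1$ be the leading eigenvalue of $A$, and choose $n_0$ with $r_{n_0}\asymp\lambda^{-3L_1/4}$. Let $\G_n$ consist of the sequences in which no word of any $H_k$ occurs inside $[-n^2/2,n^2/2]$.

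\begin{proposition}\label{cal}
The measure $R$ and the sets $\G_n$ satisfy {\rm(R1)} and {\rm(R2)}.
\end{proposition}
\begin{proof}
We have $R=m$ on $[-L_1,L_1)$. Let $h_{n_0}$ be an approximation of $\pi$ depending on these coordinates. Take the longest word $w$ whose rectangle contains $\mathbb B(h_{n_0}x,r_{n_0})$. Let $B_{n_0}(x)$ be the union of the cells of $w$ that meet this ball. Condition (G3) for $\nu_1=m$ shows that $|w|\ge L_1$ and that the cells have sides $O(\lambda^{-q}\delta^{-2}r_{n_0})$. This gives (R1).

Consider a box $B=JwI$ of stage $k$ in a chain at $x$. Claim 1 will show inductively that all the words we use lie in the range covered by $\G_n$.

The word $w$ fills the window, so $I$ contains a continuation whose first letter differs from that of $b$. By (G3), $\nu'(I\mid w)\ge\delta^2$, and likewise for $J$. Thus $\nu'(B)\ge\delta^4\nu'(w)$, and (G4) applies.

For $j<k$, cut $w$ into pieces of lengths between $L_{j+1}/4$ and $L_{j+1}/2$. Condition (G6) at stage $j$ gives
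$$Z_j(w)\le\exp(-L_j^{\gamma/2}|w|/L_{j+1})\le e^{-q^2}.$$
By (G1), the measures $\omega_j$ with $j<k$ therefore give $B$ total mass at most $\delta^{16}\nu'(B)$. So on the cells of $B$,
\begin{equation}\label{model}
R=c_k\nu'+Z_k\tom\quad\text{up to relative total variation }O(1/(\theta L)).
\end{equation}
Moreover, $Z_k(a'wb')=Z_k(w)Z^-(a')Z^+(b')Z^*(a',b')$, where the last three factors are $1+O(q^2d)$. The factor $Z^*$ equals $1$ unless $\bigl||w|-4L\bigr|\le2q$, in which case we call $B$ \emph{special}.

\smallskip\noindent\emph{Claim 1. Each end of the window advances by less than $q$ in one step.}

Otherwise, say on the right, the next box lies in $[wb]$. By (G1) and (G2), its mass is at most $\delta^{18}\nu'(w)$. This is less than $\Lambda^{-3}R(B)$.

\smallskip\noindent\emph{Claim 2. Within a stage, each end stays fixed for $O(q)$ steps.}

The columns removed in one step carry at least half of $R(B)$. By \eqref{model}, they carry a quarter of $\nu'(B)$ or a quarter of $\tom(B)$. In the second case they carry at least $\theta\nu(B)/8$, by \eqref{dom}. So, while the right end is fixed, $\nu(I\mid w)\nu'(I\mid w)$ decreases by the factor $1-\theta/8$ at each step. This product is at least $\delta^6/2$, by (G1) and \eqref{dom}. The left end is symmetric.

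\smallskip\noindent\emph{Claim 3. $\kappa(B)\lesssim q^5d\,(\eta^-+\eta^++d+1_{\rm special})$.}

Normalize all measures on the cells of $B$. The measures $\nu$ and $\nu'$ are products whose marginals differ by at most $2\eta^\pm$. By \eqref{dom} and \eqref{mix}, $\tom$ is within $O(\eta^-\eta^+/\theta^2)$ of a product whose marginals are within $O(\eta^\pm/\theta)$ of those of $\nu'$. Multiplying by $Z^-Z^+$ keeps it a product and moves the marginals by $O(q^2d)$.

Apply \eqref{mix} once more, now to \eqref{model}. It shows that $R$ is within
$$Cq^5\bigl((\eta^-+d)(\eta^++d)+d\,1_{\rm special}\bigr)$$
of a product. By (G2) and \eqref{model}, rows and columns have relative mass $O(1/(\theta L))$. So the same bound holds for $\kappa(B)$. The claim follows because $\min(\eta^-,\eta^+)\le d^2$.

\smallskip
By Claims 2 and 3 and (G5), the boxes of stage $k$ satisfy
$$\sum\kappa(B)^2\lesssim q^{11}d^2(q^2+Nd^2)\lesssim q^{13}L^{-1+\gamma}.$$
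By Claims 1 and 2, the window at level $n$ has length between $n/\log^3n$ and $n\log^3n$, and both of its ends tend to infinity. Its stage thus has $L\ge(n/\log^3n)^{1/(1+\gamma)}$. Summing over stages and using $(1-\gamma)/(1+\gamma)>1-2\gamma$ gives (R2).
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

It suffices to treat $\alpha=1/2-2\gamma$ with $\gamma$ small. It remains to define $H_k^+$.

After stage $k$, the marginal of $R$ on words of length $2L_{k+1}$ is fixed. By Propositions~\ref{cal} and~\ref{real}(a), so are the sets $X_n$ with $n^2<L_{k+1}$, whatever is chosen later. Let $H_k^+$ consist of $H_k$ and of the words that begin with a word defining some $X_n$ with $L_k\le n^2<L_{k+1}$. Since $\nu_k\le2R$ on these words, the added mass is at most $2\sum_{n^2\ge L_k}n^{-500}\le\delta^2$. With Lemma~\ref{good}, this completes the induction.

The measure $\nu_k$ avoids $H_j^+$ for all $j\le k-2$. Hence a weak limit point $\nu_\infty$ of the layers is carried by the set $K$ of Proposition~\ref{real}. As $R\ge c_\infty\nu_\infty$, we have $R(K)\ge c_\infty$.

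For large $L_1$, Proposition~\ref{real}(b) gives the required diffeomorphism. The complement of its invariant set is open and nonempty, so the diffeomorphism is not ergodic. \qed

\section*{Appendix: Proof of Lemma~\ref{trim}}
\addcontentsline{toc}{section}{Appendix: Proof of Lemma~\ref{trim}}

Regard $\nu$ as a chain on words of length $M$, with kernel $P$, reversed kernel $P^*$ and stationary law $p$. Let $G$ be the set of states outside $H$ from which both $P^{2M}$ and $(P^*)^{2M}$ are within $\delta$ of $p$. Then $p(G^c)\le3\delta$. Put $T=1_GP1_G$, $s=T^{2M}1$ and $\tau=\delta M$.

From a state of $G$, the chain visits $G^c$ during $[2M,4M]$ with probability $O(\tau)$. Hence
$$T^{4M}\varphi=s\,p(\varphi)+O(\tau\|\varphi\|_\infty),\qquad0\le s\le1,\qquad p(s)\ge1-C\tau .$$
So $T^{4M}$ preserves the cone $\{0\le\varphi\le2p(\varphi)\}$, and multiplies $p(\varphi)$ there by at least $1-C\tau$. The spectral radius $\varrho\le1$ of $T$ therefore satisfies $\varrho^{4M}\ge1-C\tau$.

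Let $u$ and $u^*$ be nonnegative eigenfunctions of $T$ and $T^*$ for $\varrho$, each with maximum $1$. The displayed formula and its reversed version give $p(u),p(u^*)\ge1-C\tau$. Define the Doob transform
$$\nu'(x_0,\dots,x_n)=\frac{u^*(x_0)\,p(x_0)\prod_iT(x_i,x_{i+1})\,u(x_n)}{\varrho^n\,p(uu^*)} .$$
It is a stationary Markov probability, it avoids $H$, and it satisfies the stated domination.

If $p(u^*\varphi)=0$, then $|p(\varphi)|\le C\tau\|\varphi\|_\infty$. Thus $(T/\varrho)^{4M}$ has norm at most $1/2$ on this invariant hyperplane. It follows that the $n$-step law of $\nu'$ from $x$ is within $C2^{-n/(4M)}/u(x)$ of its stationary law $uu^*p/p(uu^*)$. Integrating against that law gives the bound on $\beta_{\nu'}$. \qed

\begin{thebibliography}{99}
\bibitem{An} D. V. Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature, \emph{Trudy Mat. Inst. Steklov.} 90 (1967).
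\bibitem{BHS} N. Berger, C. Hoffman, V. Sidoravicius, Non-uniqueness for specifications in $\ell^{2+\epsilon}$, \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{Bk} H. Boukhecham, Existence of SRB measures for hyperbolic maps with weak regularity, arXiv:2205.15590.
\bibitem{Bo} R. Bowen, A horseshoe with positive measure, \emph{Invent. Math.} 29 (1975).
\bibitem{BK} M. Bramson, S. Kalikow, Nonuniqueness in $g$-functions, \emph{Israel J. Math.} 84 (1993).
\bibitem{DGT} N. Ding, S. Gan, Y. Tong, SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms, arXiv:2607.13530.
\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985).
\bibitem{Fr} J. Franks, Anosov diffeomorphisms on tori, \emph{Trans. Amer. Math. Soc.} 145 (1969).
\bibitem{FO} N. Friedman, D. Ornstein, On isomorphism of weak Bernoulli transformations, \emph{Adv. Math.} 5 (1970).
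\bibitem{HLT} X. Hou, W. Lin, X. Tian, Complete realization of multifractal entropy spectra and pressure functions, arXiv:2605.20617.
\bibitem{JO} A. Johansson, A. \"Oberg, Square summability of variations of $g$-functions and uniqueness of $g$-measures, \emph{Math. Res. Lett.} 10 (2003).
\bibitem{Ko} Z. Kosloff, Conservative Anosov diffeomorphisms of $\T$ without an absolutely continuous invariant measure, arXiv:1410.7707.
\bibitem{Mo} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem{Qu} A. Quas, Non-ergodicity for $C^1$ expanding maps and $g$-measures, \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{Re} E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, \emph{Acta Math.} 104 (1960).
\bibitem{RiY} T. Rivi\`ere, D. Ye, Resolutions of the prescribed volume form equation, \emph{NoDEA} 3 (1996).
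\bibitem{RY} C. Robinson, L.-S. Young, Nonabsolutely continuous foliations for an Anosov diffeomorphism, \emph{Invent. Math.} 61 (1980).
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton, 1970.
\end{thebibliography}
\end{document}
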